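# Twisted products and the approximability of Max-CSPs with structural restrictions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximum homomorphism problem when the left-hand structure, which encodes the scopes and weights of the constraints, is drawn from a fixed class of bounded arity. By iterating a twisted product, we determine the integrality gap of the Sherali-Adams hierarchy on every left-hand structure exactly, in terms of its distance from structures of small treewidth. It follows that the Sherali-Adams and Lasserre hierarchies give approximation schemes precisely on the treewidth-pliable classes. We then prove a dichotomy under Gap-ETH: a class admits a polynomial-time constant-factor approximation if and only if it lies at bounded distance from structures of bounded treewidth. For classes defined by constraint graphs, the dividing line is bounded degeneracy. These results answer two questions of Romero, Wrochna and Živný. The proof also shows that, under Gap-ETH, Densest $k$-Subgraph has no fixed-parameter $o(k)$-approximation.

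## 1 Introduction

**Restricting the left-hand side.** An instance of the Constraint Satisfaction Problem (CSP) asks for a homomorphism from a structure $\mathbf A$ to a structure $\mathbf X$. Restricting $\mathbf A$ limits how the constraints interact, while the alphabet and the constraints themselves remain arbitrary. For exact solvability and bounded arity, such restrictions are well understood. Grohe [10] proved that, unless FPT $=$ W[1], a recursively enumerable class is tractable exactly when its cores have bounded treewidth. Atserias, Bulatov and Dalmau [1] showed that the same parameter governs local consistency. Carbonnel, Romero and Živný [4] obtained the corresponding results for exact optimization and the Sherali-Adams hierarchy.

**Approximation and pliability.** Romero, Wrochna and Živný [22] studied the approximation of $\text{Max-Hom}(\mathcal A,-)$, the maximization problem whose weighted left-hand structure belongs to a class $\mathcal A$. A special case is $\text{Max-}r\text{-CSP}(\mathcal G)$, where only the constraint graph is restricted. They call $\mathcal A$ *pliable* if its members are uniformly close to structures of bounded treewidth, and they prove that the Sherali-Adams hierarchy is then an approximation scheme. This covers both Baker's technique and the regularity method.

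They suggest that pliability may also be necessary, and their concluding section raises the following questions.

1. Do fixed levels of Sherali-Adams have integrality gaps outside the pliable classes? Their test cases are graphs of unbounded average degree and cubic graphs of unbounded girth.
2. Is there a dichotomy for constant-factor approximation of $\text{Max-}r\text{-CSP}(\mathcal G)$? Bounded degeneracy suffices, and sufficiently dense graphs are hard by a result of Dinur and Manurangsi [8].

Hardness results such as [8, 11, 15] do not answer these questions, because there the reduction chooses the constraint graph. A given class may contain only graphs whose degree is tiny compared with their girth. Moreover, in Max-Hom a solution may fold $\mathbf A$ onto a small part of itself, and thereby avoid the place where a hard instance was embedded.

**Twisted products.** Barto, Butti and Dalmau [2] showed that the first level of Sherali-Adams is feasible exactly when the two structures are joined by a chain of homomorphisms and Weisfeiler-Leman equivalences. Their main step takes many copies of a structure and reconnects them by a twisted product, following Kun [14]. The result cannot be distinguished from the untwisted copies, but it has different homomorphisms. For valued structures they combine this step with dual fractional homomorphisms.

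We use the same idea to build targets. Starting from $\mathbf A$, we alternately copy and twist. The relaxation can follow the resulting chain to its end, whereas an actual solution can do so only by passing through a structure of small treewidth.

### 1.1 Contributions

**1. A decomposition theorem.** Theorem 5 constructs a chain of homomorphisms and $k$-variable equivalences from any structure $\mathbf B$ to a structure lying over $\mathbf B$. Every small piece of the last structure folds onto $\mathbf B$ through treewidth less than $k$.

Each twist is a product of Cai-Fürer-Immerman constructions [3], analysed as in [1, 6]. Iterated covers of a related kind occur in [13, 19]. Our iteration has the additional feature that it preserves Sherali-Adams and Lasserre solutions.

**2. The exact integrality gap.** Theorem 6 computes the worst-case gap of level $k$ of Sherali-Adams on any $\mathbf A$, for every $k$ at least the arity. The upper bound is essentially that of [22]; the matching lower bound is new. Corollary 7 answers the first question for all classes, and also for the Lasserre hierarchy. These results are unconditional.

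**3. A dichotomy for constant-factor approximation.** Theorem 12 shows that, under Gap-ETH, $\text{Max-Hom}(\mathcal A,-)$ has a constant-factor approximation if and only if Sherali-Adams provides one. Corollary 13 specializes this to constraint graphs and answers the second question.

The proof replaces the twisted target by a random one. We use the partial-assignment graph of Manurangsi [16], subsampled as by Chalermsook et al. [5]. Their analysis excludes bicliques, which gives $k^{o(1)}$-inapproximability of Densest $k$-Subgraph. We exclude all small subgraphs of large minimum degree, which gives the optimal factor (Corollary 10). Manurangsi, Rubinstein and Schramm [18] obtained this factor from an average-case hypothesis on planted cliques.

We do not decide whether pliability is necessary for $\text{Max-Hom}(\mathcal A,-)$ to have an approximation scheme by *arbitrary* polynomial-time algorithms.

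**Paper organisation.** Section 2 fixes the notation. Section 3 introduces foldings, on which both lower bounds rely. Section 4 proves the decomposition theorem and applies it to the hierarchies. Section 5 proves the dichotomy.

## 2 Preliminaries

**Relational structures.** All structures are finite. Throughout, $r\ge2$ is a fixed bound on the arity, and the signature may vary within a class. A *constraint* of $\mathbf Y$ is an expression $R(\mathbf y)$ with $\mathbf y\in R^{\mathbf Y}$. We write $\{\mathbf y\}$ for the set of entries of a tuple. Relations may be empty, and substructures need not be induced.

The *Gaifman graph* joins two distinct elements if they occur in a common constraint. Its treewidth is denoted by $\operatorname{tw}(\mathbf Y)$. A homomorphism *factors through treewidth less than $k$* if it is a composition of homomorphisms $\mathbf S\to\mathbf C\to\mathbf B$ with $\operatorname{tw}(\mathbf C)<k$. A graph is *$D$-degenerate* if each non-empty subgraph has a vertex of degree at most $D$.

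We write $\mathbf Y\equiv_k\mathbf Y'$ if Duplicator wins the bijective $k$-pebble game. In each round, Spoiler lifts a pair of pebbles, Duplicator names a bijection, and Spoiler places the pair on an element and its image. Duplicator must always maintain a partial isomorphism. The game characterizes $k$-variable counting logic [12], and on graphs the $(k-1)$-dimensional Weisfeiler-Leman algorithm [3].

**Valued structures.** A *valued structure* $\mathbf A$ interprets each symbol $R$ as a function $R^{\mathbf A}\colon A^{\operatorname{ar}(R)}\to\mathbb Q_{\ge0}$. Its *support* $\mathbf A^+$ consists of the tuples of positive value. The constraints, Gaifman graph and treewidth of $\mathbf A$ are those of $\mathbf A^+$. We denote the set of constraints by $\mathcal C_{\mathbf A}$ and ignore the trivial case where it is empty. For $h\colon A\to X$, let

$$\operatorname{Val}(\mathbf A,\mathbf X,h)=\sum_{R(\mathbf a)\in\mathcal C_{\mathbf A}}R^{\mathbf A}(\mathbf a)\,R^{\mathbf X}(h(\mathbf a)),\qquad \operatorname{Opt}(\mathbf A,\mathbf X)=\max_h\operatorname{Val}(\mathbf A,\mathbf X,h).$$

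As in [22], an *$\alpha$-approximation* for $\text{Max-Hom}(\mathcal A,-)$ is only required to estimate the optimum. Given $\mathbf A\in\mathcal A$ and $\mathbf X$, it outputs a number between $\operatorname{Opt}(\mathbf A,\mathbf X)$ and $\alpha\operatorname{Opt}(\mathbf A,\mathbf X)$.

The distance $d_{\rm opt}(\mathbf A,\mathbf C)$ is the infimum of all $\varepsilon$ such that $\operatorname{Opt}(\mathbf A,\mathbf X)$ and $\operatorname{Opt}(\mathbf C,\mathbf X)$ are within a factor $e^\varepsilon$ for every $\mathbf X$. Put

$$\operatorname{dist}_k(\mathbf A)=\inf\{d_{\rm opt}(\mathbf A,\mathbf C): \operatorname{tw}(\mathbf C)<k\}.$$

A class $\mathcal A$ is *pliable* if $\sup_{\mathbf A\in\mathcal A}\operatorname{dist}_k(\mathbf A)\to0$ as $k\to\infty$.

Let $\mathcal A_{\mathcal G}$ be the class of valued structures of arity at most $r$ whose Gaifman graph belongs to $\mathcal G$. The problem $\text{Max-}r\text{-CSP}(\mathcal G)$ is equivalent to $\text{Max-Hom}(\mathcal A_{\mathcal G},-)$. The class $\mathcal A_{\mathcal G}$ is pliable exactly when $\mathcal G$ is fractionally treewidth-fragile [22], and this may be taken as the definition of the latter term here.

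**The hierarchies.** A *$k$-local distribution* from $A$ to $X$ is a family $p=(p_V)$, indexed by the sets $V\subseteq A$ with $|V|\le k$. Each $p_V$ is a distribution on maps $V\to X$, and these distributions are consistent under restriction. For $k\ge r$, the *value* of $p$ is

$$\sum_{R(\mathbf a)\in\mathcal C_{\mathbf A}}R^{\mathbf A}(\mathbf a)\,\mathbb E_{f\sim p_{\{\mathbf a\}}}R^{\mathbf X}(f(\mathbf a)).$$

The maximum value is the Sherali-Adams optimum $\mathrm{SA}^k(\mathbf A,\mathbf X)$. It is computable in polynomial time for fixed $k$.

For $2j\le k$, we call $p$ *$j$-positive* if the matrix with entries

$$\Pr_{h\sim p_{V\cup W}}[h|_V=f,\ h|_W=g],\qquad |V|,|W|\le j,$$

indexed by the pairs $(V,f)$ and $(W,g)$, is positive semidefinite. Level $j$ of the Lasserre hierarchy maximizes the value over $j$-positive $2j$-local distributions.

The suprema over $\mathbf X$ of the ratios of these relaxations to $\operatorname{Opt}(\mathbf A,\mathbf X)$ are denoted by $\operatorname{gap}_k(\mathbf A)$ and $\operatorname{gap}^{\rm Las}_j(\mathbf A)$. If the optimum is zero then so are the relaxations, and such $\mathbf X$ are omitted.

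## 3 Foldings

Fix a valued structure $\mathbf A$ and $k\ge r$. A *$k$-folding* $F=(\mathcal D,\mathbf C,\varphi,\psi)$ of $\mathbf A$ consists of:

- a set $\mathcal D\subseteq\mathcal C_{\mathbf A}$;
- a structure $\mathbf C$ with $\operatorname{tw}(\mathbf C)<k$;
- a map $\varphi\colon A\to C$ that sends each member of $\mathcal D$ to a constraint of $\mathbf C$;
- a homomorphism $\psi\colon\mathbf C\to\mathbf A^+$.

The weight that $F$ places on a constraint $R(\mathbf b)\in\mathcal C_{\mathbf A}$ is

$$w_F(R(\mathbf b))=\sum_{R(\mathbf a)\in\mathcal D,\ \psi\varphi(\mathbf a)=\mathbf b}R^{\mathbf A}(\mathbf a).$$

Only finitely many vectors $w_F$ arise, and we keep one folding for each. Let $w_{\mathbf A}$ be the vector of weights of $\mathbf A$, and consider the dual linear programs

$$\lambda_k(\mathbf A)=\min\Big\{\sum_Fx_F:\ x\ge0,\ \sum_Fx_Fw_F\ge w_{\mathbf A}\Big\}=\max\big\{\langle w_{\mathbf A},\omega\rangle:\ \omega\ge0,\ \langle w_F,\omega\rangle\le1\ \text{for all }F\big\}.$$

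The first program is feasible, since each single constraint yields a folding. Hence both have rational optimal solutions. We call an optimal $\omega$ a *$k$-witness*. The first program is a version of the fractional covers used in [2, 4, 22].

*Example 1.* For a graph $G$, let $\mathbf A_G$ have a separate binary symbol for each edge, with weight one on an orientation of that edge. In any folding, $\psi\varphi$ fixes both ends of every edge in $\mathcal D$. Thus $\mathcal D$ is a subgraph of treewidth less than $k$, and $w_F$ is its indicator vector. So $\lambda_k(\mathbf A_G)$ is the fractional number of such subgraphs needed to cover $E(G)$.

In contrast, every loopless digraph with a single relation symbol has $\lambda_2\le4$. Indeed, map its vertices at random to the two ends of an arc chosen with probability proportional to its weight.

**Lemma 1.** *Let $p$ be a $k$-local distribution from $A$ to $X$, let $\operatorname{tw}(\mathbf C)<k$, and let $\psi\colon C\to A$ be a map. There is a random map $h\colon C\to X$ such that, for each constraint $R(\mathbf c)$ of $\mathbf C$, the tuple $h(\mathbf c)$ is distributed as $f(\psi(\mathbf c))$ with $f\sim p_{\{\psi(\mathbf c)\}}$.*

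*Proof.* Take a rooted tree decomposition with bags of size at most $k$. Give each bag $V$ the distribution of $f\circ\psi|_V$, where $f\sim p_{\psi(V)}$. These distributions agree on intersections. Sample the root bag, and then sample each other bag conditionally on its intersection with its parent. Every bag receives its prescribed distribution, and every constraint lies in a bag. ∎

**Lemma 2.** $\operatorname{gap}_k(\mathbf A)\le\lambda_k(\mathbf A)$.

*Proof.* Given a $k$-local distribution $p$ from $A$ to $X$, put $\omega_p(R(\mathbf b))=\mathbb E_{f\sim p_{\{\mathbf b\}}}R^{\mathbf X}(f(\mathbf b))$. For a folding $F$, let $h$ be the random map given by Lemma 1. The expected value of $h\varphi$ is at least $\langle w_F,\omega_p\rangle$, so $\langle w_F,\omega_p\rangle\le\operatorname{Opt}(\mathbf A,\mathbf X)$. For an optimal $x$, the value of $p$ is therefore

$$\langle w_{\mathbf A},\omega_p\rangle\le\sum_Fx_F\langle w_F,\omega_p\rangle\le\lambda_k(\mathbf A)\operatorname{Opt}(\mathbf A,\mathbf X).\qquad∎$$

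All our targets have the following form. Given a homomorphism $\pi\colon\mathbf Y\to\mathbf A^+$ and a $k$-witness $\omega$, define a valued structure $\mathbf Y[\omega]$ on $Y$ by

$$R^{\mathbf Y[\omega]}(\mathbf y)=\begin{cases}\omega(R(\pi(\mathbf y)))&\text{if }\mathbf y\in R^{\mathbf Y},\\0&\text{otherwise.}\end{cases}$$

A homomorphism $s\colon\mathbf A^+\to\mathbf Y$ with $\pi s=\mathrm{id}$ is called a *section*. It has value $\langle w_{\mathbf A},\omega\rangle=\lambda_k(\mathbf A)$.

For an arbitrary map $g\colon A\to Y$, let $\mathbf S_g$ be the substructure of $\mathbf Y$ with universe $g(A)$ whose constraints are the $R(g(\mathbf a))$ with $R(\mathbf a)\in\mathcal C_{\mathbf A}$ and $g(\mathbf a)\in R^{\mathbf Y}$. Only constraints that are mapped into $\mathbf S_g$ contribute to the value of $g$.

**Lemma 3.** *Let $\mathbf S$ be a substructure of $\mathbf S_g$ with universe $g(A)$ on which $\pi$ factors through treewidth less than $k$. Then the constraints that $g$ maps into $\mathbf S$ contribute at most $1$ in total to $\operatorname{Val}(\mathbf A,\mathbf Y[\omega],g)$.*

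*Proof.* Let $\mathcal D$ be the set of these constraints, and write $\pi|_{\mathbf S}=\psi\varphi$, where $\varphi\colon\mathbf S\to\mathbf C$ and $\operatorname{tw}(\mathbf C)<k$. Then $F=(\mathcal D,\mathbf C,\varphi g,\psi)$ is a $k$-folding, and the contribution equals $\langle w_F,\omega\rangle\le1$. ∎

## 4 Classes approximated by the hierarchies

### 4.1 The decomposition theorem

Let $\pi\colon\mathbf Y\to\mathbf B$ be a homomorphism. A *$k$-local section* of $\pi$ is a $k$-local distribution from $B$ to $Y$ supported on partial homomorphisms $f$ with $\pi f=\mathrm{id}$. We first describe a single twist.

**Lemma 4.** *For every structure $\mathbf B$ and every $k\ge r$, there are structures $\mathbf B^{(0)},\mathbf B^{(1)}$ with projections $\pi$ to $\mathbf B$ such that:*

1. *$\mathbf B^{(0)}$ has a section, and $\mathbf B^{(0)}\equiv_k\mathbf B^{(1)}$ by a strategy that respects the projections;*
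2. *$\mathbf B^{(1)}$ has a $k$-local section that is $j$-positive whenever $3j\le k$;*
3. *every substructure of $\mathbf B^{(1)}$ on which $\pi$ is injective has treewidth less than $k$.*

*Proof.* Let $\mathcal H$ be the set of connected subgraphs of the Gaifman graph of $\mathbf B$ that have treewidth at least $k$. Fix a vertex $o_H$ in each $H\in\mathcal H$. A *coordinate* is a pair $(H,e)$ with $H\in\mathcal H$ and $e\in E(H)$. For $V\subseteq B$, let $I_V$ be the set of coordinates whose edge meets $V$, and abbreviate $I_{\{b\}}$ to $I_b$.

For $\iota\in\{0,1\}$, the elements of $\mathbf B^{(\iota)}$ are the pairs $(b,\zeta)$ with $b\in B$ and $\zeta\in\mathbb F_2^{I_b}$ such that

$$\sum_{e\in E(H),\ e\ni b}\zeta_{H,e}=\iota\cdot[b=o_H]\qquad\text{for all }H\in\mathcal H\text{ containing }b.\tag{1}$$

A tuple $((b_1,\zeta^1),\dots,(b_t,\zeta^t))$ belongs to $R$ if $(b_1,\dots,b_t)\in R^{\mathbf B}$ and any two of the vectors $\zeta^i$ agree on their common coordinates. The projection is $\pi(b,\zeta)=b$. The map $b\mapsto(b,0)$ is a section of $\mathbf B^{(0)}$.

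*Item 3.* Suppose that $\pi$ is injective on a substructure of treewidth at least $k$. Some component of its Gaifman graph projects isomorphically onto a graph $H\in\mathcal H$. The elements above the two ends of an edge $e$ of $H$ occur in a common constraint, so they agree on the coordinate $(H,e)$. Summing (1) over the vertices of $H$ gives $0=1$, a contradiction.

*Item 2.* By the theorem of Seymour and Thomas [24], a graph $H$ of treewidth at least $k$ has a *haven*. This assigns to each set $V$ of at most $k$ vertices a component $\eta_H(V)$ of $H-V$, in such a way that $V\subseteq W$ implies $\eta_H(W)\subseteq\eta_H(V)$.

For $V\subseteq B$ with $|V|\le k$, choose a vertex $v_H\in\eta_H(V\cap V(H))$ for every $H\in\mathcal H$. Consider the vectors $\xi$ over $\mathbb F_2$, indexed by all coordinates, that satisfy

$$\sum_{e\in E(H),\ e\ni b}\xi_{H,e}=[b=o_H]+[b=v_H]\qquad\text{for all }H\in\mathcal H,\ b\in V(H).$$

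They form an affine space, which is non-empty because each $H$ is connected. Let $Z_V$ be its projection to $I_V$.

The space $Z_V$ does not depend on the choice of the $v_H$. Indeed, moving $v_H$ along a path inside its component changes no coordinate in $I_V$. For $V\subseteq W$ with $|W|\le k$, we may therefore use the same vertices $v_H$ for both sets. Hence restriction is a surjective affine map $Z_W\to Z_V$, and the uniform distributions on these spaces are consistent.

Since $v_H\notin V$, each $\xi\in Z_V$ defines a partial homomorphism $b\mapsto(b,\xi|_{I_b})$ from $V$ to $\mathbf B^{(1)}$. This gives a $k$-local section.

For positivity we use the argument of Grigoriev [9] and Schoenebeck [23]. Let $3j\le k$. For $|V|\le j$ and $J\subseteq I_V$, put $\chi_J(\xi)=(-1)^{\sum_{i\in J}\xi_i}$. Let $M$ be the matrix indexed by the pairs $(V,J)$ with entries $\mathbb E_{\xi\in Z_{V\cup V'}}[\chi_J\chi_{J'}]$.

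A character is either constant or balanced on an affine space, so these entries lie in $\{0,1,-1\}$. Suppose that $\chi_J\chi_{J'}$ and $\chi_{J'}\chi_{J''}$ are constant. Working in $Z_{V\cup V'\cup V''}$, we see that $\chi_J\chi_{J''}$ is constant and equal to their product. Thus $M$ is block diagonal, with each block of the form $uu^T$ for a sign vector $u$, and so $M$ is positive semidefinite. The indicator of any event determined by $\xi|_{I_V}$ is a linear combination of the $\chi_J$ with $J\subseteq I_V$. Hence the local section is $j$-positive.

*Item 1.* Duplicator maintains a vector $\xi\in Z_V$, where $V$ is the set of projections of the pebbled elements. Every pebbled pair has the form $(b,\zeta)\mapsto(b,\zeta+\xi|_{I_b})$. Translation preserves both agreement and disagreement of coordinates, so the pebbles define a partial isomorphism.

When a pair is lifted, she restricts $\xi$ to the remaining set $V$, which has at most $k-1$ elements. For every $b\in B$ she chooses an extension $\xi^b\in Z_{V\cup\{b\}}$. She then plays the bijection $(b,\zeta)\mapsto(b,\zeta+\xi^b|_{I_b})$, which preserves her invariant. ∎

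One twist obstructs only those substructures that project injectively. Repeating it deals with all small substructures.

**Theorem 5.** *Let $\mathbf B$ be a structure, and let $k\ge r$ and $m\ge1$. There is a chain*

$$\mathbf B=\mathbf Y_0\to\mathbf Y_0^{(0)}\equiv_k\mathbf Y_1\to\mathbf Y_1^{(0)}\equiv_k\cdots\equiv_k\mathbf Y_m$$

*and a homomorphism $\pi\colon\mathbf Y_m\to\mathbf B$ such that:*

1. *$\pi$ has a $k$-local section that is $j$-positive whenever $3j\le k$;*
2. *on every substructure of $\mathbf Y_m$ with at most $m$ elements, $\pi$ factors through treewidth less than $k$.*

*Proof.* Set $\mathbf Y_{i+1}=\mathbf Y_i^{(1)}$, and let $\pi$ be the composition of the projections.

For item 1, we show that local sections compose. Let $p$ be a $k$-local section of $\mathbf Y_i\to\mathbf B$, and let $q$ be one of $\mathbf Y_{i+1}\to\mathbf Y_i$. Given $V$, sample $f\sim p_V$ and then $g\sim q_{f(V)}$, and output $gf$. This is a $k$-local section of $\mathbf Y_{i+1}\to\mathbf B$, and the output determines both $f$ and $g$.

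The entry of its positivity matrix at $(V,gf)$ and $(W,g'f')$ is the product of two entries. One is that of $p$ at $(V,f)$ and $(W,f')$. The other is that of $q$ at $(f(V),g)$ and $(f'(W),g')$. Apart from zero rows and columns, the matrix is thus a principal submatrix of the Kronecker product of the matrices of $p$ and $q$. So $j$-positivity is preserved, and item 1 follows by induction.

For item 2, let $\mathbf S_m$ be a non-empty substructure with at most $m$ elements, and let $\mathbf S_i$ be its image in $\mathbf Y_i$. Then

$$1\le|S_0|\le|S_1|\le\dots\le|S_m|\le m,$$

so $|S_i|=|S_{i+1}|$ for some $i$. The projection to $\mathbf Y_i$ is then injective on $\mathbf S_{i+1}$, and Lemma 4 gives $\operatorname{tw}(\mathbf S_{i+1})<k$. The required factorization is $\mathbf S_m\to\mathbf S_{i+1}\to\mathbf B$. ∎

### 4.2 Characterizing the integrality gap

**Theorem 6.** *For every valued structure $\mathbf A$ and every $k\ge r$,*

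$$\operatorname{gap}_k(\mathbf A)=\lambda_k(\mathbf A)=e^{2\operatorname{dist}_k(\mathbf A)}\qquad\text{and}\qquad\lambda_{3k}(\mathbf A)\le\operatorname{gap}^{\rm Las}_k(\mathbf A)\le\lambda_{2k}(\mathbf A).$$

*Proof.* Write $\lambda=\lambda_k(\mathbf A)$, and let $\omega$ be a $k$-witness. Apply Theorem 5 to $\mathbf B=\mathbf A^+$ with $m=|A|$, and put $\mathbf Y=\mathbf Y_m$. The local section has value $\lambda$ in $\mathbf Y[\omega]$. On the other hand, every $\mathbf S_g$ has at most $m$ elements, so Theorem 5 and Lemma 3 give

$$\operatorname{Opt}(\mathbf A,\mathbf Y[\omega])\le1.\tag{2}$$

Hence $\operatorname{gap}_k(\mathbf A)\ge\lambda$, and Lemma 2 gives equality.

The same construction with $3k$ in place of $k$ yields a $k$-positive solution, which proves the lower bound for Lasserre. The upper bound follows from Lemma 2 with $2k$ in place of $k$.

Next, let $\mathbf C$ be a valued structure with $\operatorname{tw}(\mathbf C)<k$ and $d_{\rm opt}(\mathbf A,\mathbf C)\le\varepsilon$. Form $\mathbf B[\omega]$ using the identity projection. Since $\operatorname{Opt}(\mathbf A,\mathbf B[\omega])\ge\lambda$, some map $\psi\colon C\to A$ has value at least $e^{-\varepsilon}\lambda$ in $\mathbf B[\omega]$.

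Apply Lemma 1 to $\psi$ and the local section. The resulting map $C\to Y$ has value at least $e^{-\varepsilon}\lambda$ in $\mathbf Y[\omega]$. Therefore $\operatorname{Opt}(\mathbf A,\mathbf Y[\omega])\ge e^{-2\varepsilon}\lambda$, and (2) gives $\lambda\le e^{2\varepsilon}$. Thus $\lambda\le e^{2\operatorname{dist}_k(\mathbf A)}$.

For the reverse inequality, take an optimal solution $x$ of the first linear program. For each folding $F=(\mathcal D,\mathbf C,\varphi,\psi)$, define a valued structure $\mathbf C_F$ on $C$ by giving $R(\mathbf c)$ the total weight of its preimages in $\mathcal D$. Let $\mathbf C^*$ be the disjoint union of the scaled structures $x_F\mathbf C_F$. It has treewidth less than $k$.

Composing with $\varphi$ shows that $\operatorname{Opt}(\mathbf C_F,\mathbf X)\le\operatorname{Opt}(\mathbf A,\mathbf X)$. Composing an optimal map $A\to X$ with the maps $\psi$, and using $\sum_Fx_Fw_F\ge w_{\mathbf A}$, shows that $\operatorname{Opt}(\mathbf C^*,\mathbf X)\ge\operatorname{Opt}(\mathbf A,\mathbf X)$. So, for all $\mathbf X$,

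$$\operatorname{Opt}(\mathbf A,\mathbf X)\le\operatorname{Opt}(\mathbf C^*,\mathbf X)\le\lambda\operatorname{Opt}(\mathbf A,\mathbf X).$$

Scaling $\mathbf C^*$ by rationals tending to $\lambda^{-1/2}$ gives $\operatorname{dist}_k(\mathbf A)\le\frac12\ln\lambda$. ∎

The answer to the first question is now immediate.

**Corollary 7.** *Let $\mathcal A$ be a class of valued structures of bounded arity. The following are equivalent:*

1. *$\mathcal A$ is pliable;*
2. *for every $\varepsilon>0$, some fixed level of Sherali-Adams has gap at most $1+\varepsilon$ on $\mathcal A$;*
3. *for every $\varepsilon>0$, some fixed level of Lasserre has gap at most $1+\varepsilon$ on $\mathcal A$.*

Both test cases mentioned in the introduction give non-pliable classes $\mathcal A_{\mathcal G}$ [22]. For each of them, there is therefore a gap bounded away from $1$ that persists at every fixed level of both hierarchies.

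When only the constraint graph is restricted, one twist suffices, and the gap occurs between Weisfeiler-Leman equivalent targets. For valued structures, the partial isomorphisms in the pebble game are required to preserve values.

**Corollary 8.** *If $\mathcal G$ is not fractionally treewidth-fragile, then there is $\varepsilon>0$ with the following property. For every $k\ge r$, there are $\mathbf A\in\mathcal A_{\mathcal G}$ and $\mathbf X\equiv_k\mathbf X'$ with $\operatorname{Opt}(\mathbf A,\mathbf X)\ge1+\varepsilon$ and $\operatorname{Opt}(\mathbf A,\mathbf X')\le1$.*

*Proof.* By Theorem 6, there is $\varepsilon>0$ such that for every $k\ge r$ some $\mathbf A\in\mathcal A_{\mathcal G}$ has $\lambda_k(\mathbf A)\ge1+\varepsilon$. Give every constraint of $\mathbf A$ its own symbol. This only removes foldings, so $\lambda_k$ does not decrease.

Let $\mathbf B=\mathbf A^+$, let $\omega$ be a $k$-witness, and take $\mathbf X=\mathbf B^{(0)}[\omega]$ and $\mathbf X'=\mathbf B^{(1)}[\omega]$. Lemma 4 gives $\mathbf X\equiv_k\mathbf X'$ and a section of value $\lambda_k(\mathbf A)$ in $\mathbf X$. If a map $g$ sends $R(\mathbf a)$ to a constraint of $\mathbf B^{(1)}$, then $\pi g(\mathbf a)=\mathbf a$. Hence $\pi$ is injective on the elements that occur in constraints of $\mathbf S_g$, and $\operatorname{tw}(\mathbf S_g)<k$ by Lemma 4. Lemma 3 now bounds the value of $g$ by $1$. ∎

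## 5 Classes with a constant-factor approximation

We use the randomized Gap Exponential Time Hypothesis [7, 17]. We state it in its bounded-occurrence form, which is equivalent to the usual one by the degree reduction of [20].

**Gap-ETH.** There are $\delta,\gamma\in(0,1)$ and $\Delta\in\mathbb N$ such that no bounded-error randomized algorithm running in time $O(2^{\delta n})$ solves the following problem. The input is a 3-CNF formula with $n$ variables, each occurring in at most $\Delta$ clauses. The task is to distinguish satisfiable formulas from those in which every assignment falsifies at least $\gamma n$ clauses.

We call formulas of the second kind *far from satisfiable*.

### 5.1 Graphs with degenerate small subgraphs

The order of the quantifiers in the next statement is essential: $D$ does not depend on $m$.

**Proposition 9.** *For every $\beta\le1/4$ that is a power of $1/2$, there is an integer $D$ such that the following holds for every fixed $m$. A randomized algorithm, running in time polynomial in $e^{2\beta n}$, maps a formula as above to an $m$-partite graph $Z$ with $O(e^{2\beta n})$ vertices. For all sufficiently large $n$, with probability at least $9/10$:*

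1. *if the formula is satisfiable, then $Z$ has a clique with one vertex in each part;*
2. *if the formula is far from satisfiable, then every subgraph of $Z$ with at most $m$ vertices is $D$-degenerate.*

*Proof.* Set

$$\theta=\frac{\beta}{1-\beta},\qquad\kappa=\frac{\theta^3\gamma}{6\Delta},\qquad d=\lceil2/\kappa\rceil,\qquad D=\lceil4d/\kappa\rceil.$$

A *sample* is a random set $T$ of literals. Independently for each variable $x$, it contains $x$ with probability $\beta$, contains $\neg x$ with probability $\beta$, and otherwise contains neither. A sample is *valid* if it falsifies no clause, that is, if there is no clause all of whose literals have their negations in $T$.

Each of the $m$ parts of $Z$ consists of $\lceil4m(1-\beta)^{-n}\rceil$ independent samples, regarded as distinct vertices even when they are equal as sets. Two samples in different parts are adjacent if both are valid and their union contains no complementary pair of literals. With $Q=5m^2$, the number $N$ of vertices satisfies

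$$N(1-\beta)^n\le Q\qquad\text{and}\qquad N\le Qe^{2\beta n}.$$

If the formula has a satisfying assignment, then a sample consists of true literals with probability $(1-\beta)^n$. Such samples are valid and mutually consistent. Every part contains one, except with probability at most $me^{-4m}<1/10$. This proves item 1.

From now on, suppose that the formula is far from satisfiable. For a set $U$ of literals, let $a$ be the number of variables with neither literal in $U$, and let $b$ be the number with both. Put $\mu(U)=(1-\theta)^a(1+\theta)^b$. Then

$$\Pr[T\subseteq U]=(1-\beta)^n\mu(U).$$

Let $U^*=\{\ell:\neg\ell\notin U\}$. Passing from $U$ to $U^*$ exchanges $a$ and $b$, so $\mu(U)\mu(U^*)=(1-\theta^2)^{a+b}$.

Extend to a full assignment the values of those variables that have exactly one literal in $U$. This assignment falsifies at least $\gamma n$ clauses, and at least $\gamma n-\Delta(a+b)$ of them involve only those variables. Among the latter, choose greedily a family of $c$ clauses with pairwise disjoint variables. Each clause meets at most $3\Delta$ clauses, so $a+b+c\ge\gamma n/(3\Delta)$.

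Conditionally on $T\subseteq U^*$, the sample falsifies these $c$ clauses independently, each with probability at least $\theta^3$. Consequently,

$$\mu(U)\cdot\Pr[T\subseteq U^*,\ T\text{ valid}]\le(1-\beta)^n(1-\theta^2)^{a+b}(1-\theta^3)^c\le(1-\beta)^ne^{-2\kappa n}.$$

Call $U$ *thin* if $\mu(U)\le e^{-\kappa n}$. We have shown that

$$U\text{ is not thin}\quad\Longrightarrow\quad\Pr[T\subseteq U^*,\ T\text{ valid}]\le(1-\beta)^ne^{-\kappa n}.\tag{3}$$

There are $4^n$ sets of literals. The probability that some thin set contains $d$ of the samples is therefore at most

$$4^n(Qe^{-\kappa n})^d\le Q^d(4e^{-2})^n=o(1).$$

Outside this event, the union of any $d$ samples is not thin.

Now suppose that $Z$ has a subgraph with $h\le m$ vertices and minimum degree greater than $D$. In a uniformly random ordering of its vertices, each vertex has fewer than $d$ earlier neighbours with probability at most $d/(D+1)\le\kappa/4$. (This ordering argument is familiar from bounds on contagious sets [21].) Fix an ordering in which the number $s$ of such vertices is at most $\kappa h/4$, and call them *seeds*.

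For each non-seed, designate $d$ earlier neighbours and let $U$ be their union. Then $U$ is not thin, and the non-seed is a valid sample contained in $U^*$.

We bound the probability that any such sequence of samples exists. For each $h$, there are at most $(1+m^d)^m$ ways to specify the positions of the seeds and of the designated neighbours. Fix one of them. There are at most $N^h$ sequences of distinct vertices. Exposing their samples in order and applying (3) at each non-seed, we find that the expected number of sequences with the stated properties is at most

$$N^h\big((1-\beta)^ne^{-\kappa n}\big)^{h-s}\le Q^h\exp\big(2\beta sn-\kappa(h-s)n\big)\le Q^me^{-\kappa n/2}.$$

The last step uses $2\beta s\le\kappa h/8$ and $h-s\ge3h/4$. Since $m$ is fixed, the sum over all $h$ and all choices of positions is $o(1)$. This proves item 2. ∎

Recall that Densest $k$-Subgraph asks for the maximum number of edges spanned by $k$ vertices of a graph.

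**Corollary 10.** *Assume Gap-ETH. No algorithm with running time $f(k)N^{O(1)}$ approximates Densest $k$-Subgraph on $N$-vertex graphs within a factor $o(k)$.*

*Proof.* Choose $\beta$ small in terms of $\delta$ and the exponent of the algorithm, and let $D$ be given by Proposition 9. Fix $k$ so large that the approximation factor is less than $(k-1)/(2D)$, and take $m=k$. The optimum is $\binom k2$ in the first case of the proposition and at most $Dk$ in the second. The algorithm distinguishes these cases in total time $O(2^{\delta n})$. ∎

### 5.2 Characterizing constant-factor approximability

Degeneracy implies small treewidth after a constant fraction of the constraints has been selected.

**Lemma 11.** *Let $\mathbf S$ be a structure of arity at most $r$ with a $D$-degenerate Gaifman graph. There is a random substructure of $\mathbf S$, with the same universe and treewidth less than $r$, that contains each constraint with probability at least $(e(D+1))^{-r}$.*

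*Proof.* Order the elements so that each has at most $D$ earlier neighbours. Select each element independently with probability $1/(D+1)$. Keep a constraint $R(\mathbf y)$ if every element of $\{\mathbf y\}$ is selected and none of them has a selected earlier neighbour outside $\{\mathbf y\}$. This happens with probability at least

$$(D+1)^{-r}\Big(1-\frac1{D+1}\Big)^{rD}\ge(e(D+1))^{-r}.$$

If an element occurs in a kept constraint, then all its selected earlier neighbours occur in that constraint. So, in the new Gaifman graph, each element and its earlier neighbours form a clique of size at most $r$. This graph is chordal and has treewidth less than $r$. ∎

**Theorem 12.** *Assume Gap-ETH, and let $\mathcal A$ be any class of valued structures of arity at most $r$. The following are equivalent:*

1. *level $r$ of Sherali-Adams has bounded gap on $\mathcal A$;*
2. *$\sup_{\mathbf A\in\mathcal A}\operatorname{dist}_k(\mathbf A)<\infty$ for some $k$;*
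3. *$\text{Max-Hom}(\mathcal A,-)$ has a polynomial-time constant-factor approximation;*
4. *$\text{Max-Hom}(\mathcal A,-)$ has a randomized constant-factor approximation with running time $f(\mathbf A)\|\mathbf X\|^{O(1)}$, where $f$ is an arbitrary function and $\|\mathbf X\|$ is the size of $\mathbf X$.*

*Proof.* The implications $(1)\Rightarrow(2)\Rightarrow(3)$ follow from Theorem 6, and $(3)\Rightarrow(4)$ is trivial.

For $(4)\Rightarrow(1)$, suppose that there is an $\alpha$-approximation with running time $f(\mathbf A)\|\mathbf X\|^c$. By repetition we may assume that it errs with probability at most $1/10$. Choose $\beta$ sufficiently small in terms of $\delta$, $r$ and $c$. Let $D$ be given by Proposition 9, and put $L=(e(D+1))^r$.

If (1) fails, then by Theorem 6 some $\mathbf A\in\mathcal A$ has $\lambda_r(\mathbf A)>\alpha L$. Fix this $\mathbf A$ and an $r$-witness $\omega$. Neither depends on the input formula, so both can be built into the algorithm that follows.

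Given a formula, construct $Z$ with $m=|A|$, and index its parts by the elements of $A$. Let $\pi\colon V(Z)\to A$ send each vertex to its part. Define a structure $\mathbf Y$ on $V(Z)$ by putting $\mathbf z\in R^{\mathbf Y}$ if $\pi(\mathbf z)\in R^{\mathbf A^+}$ and any two distinct entries of $\mathbf z$ are adjacent in $Z$. Then $\pi\colon\mathbf Y\to\mathbf A^+$ is a homomorphism, and the Gaifman graph of $\mathbf Y$ is a subgraph of $Z$. We run the approximation algorithm on $(\mathbf A,\mathbf Y[\omega])$.

In the first case of Proposition 9, the clique defines a section of $\pi$. Hence

$$\operatorname{Opt}(\mathbf A,\mathbf Y[\omega])\ge\lambda_r(\mathbf A)>\alpha L.$$

In the second case, consider any map $g\colon A\to Y$. The structure $\mathbf S_g$ has at most $m$ elements, so its Gaifman graph is $D$-degenerate. Let $\mathbf S$ be the random substructure of $\mathbf S_g$ given by Lemma 11. The constraints that $g$ maps into $\mathbf S$ contribute at least $\operatorname{Val}(\mathbf A,\mathbf Y[\omega],g)/L$ in expectation. By Lemma 3, they always contribute at most $1$. Thus

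$$\operatorname{Opt}(\mathbf A,\mathbf Y[\omega])\le L.$$

Comparing the output of the algorithm with $\alpha L$ therefore distinguishes the two kinds of formulas with probability at least $4/5$. The target has size $e^{O(\beta rn)}$, so for our choice of $\beta$ the total running time is $O(2^{\delta n})$. This contradicts Gap-ETH. ∎

Finally, we answer the second question.

**Corollary 13.** *Assume Gap-ETH, and let $\mathcal G$ be any class of graphs and $r\ge2$. The following are equivalent:*

1. *$\mathcal G$ has bounded degeneracy;*
2. *$\text{Max-}r\text{-CSP}(\mathcal G)$ has a polynomial-time constant-factor approximation.*

*Proof.* If all graphs in $\mathcal G$ are $D$-degenerate, then Lemma 11 gives $\lambda_r(\mathbf A)\le(e(D+1))^r$ for every $\mathbf A\in\mathcal A_{\mathcal G}$. So $(1)\Rightarrow(2)$ follows from Lemma 2.

Conversely, suppose that $G\in\mathcal G$ has a subgraph $G_0$ of minimum degree at least $d$. A subgraph of treewidth less than $r$ contains at most $(r-1)|V(G_0)|$ edges of $G_0$. By Example 1,

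$$\lambda_r(\mathbf A_G)\ge\frac{|E(G_0)|}{(r-1)|V(G_0)|}\ge\frac d{2(r-1)}.$$

If the degeneracy of $\mathcal G$ is unbounded, then so is $\lambda_r$ on $\mathcal A_{\mathcal G}$. Theorems 6 and 12 then exclude a constant-factor approximation. ∎
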